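\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\title[Index bounds in every degree]{Index bounds in every degree for free boundary minimal hypersurfaces of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compare the Jacobi spectrum of an embedded free boundary minimal hypersurface of a convex body in $\R^{n+1}$, $3\le n\le 6$, with the spectrum of the Hodge Laplacian on forms of every degree. This extends a theorem of Sargent on $1$-forms. It follows that the sum of all the Betti numbers is at most an absolute constant times the index, plus a constant depending only on the body. No bound on the volume is assumed. The main step is an estimate of the same form for the total curvature.
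\end{abstract}
\maketitle

\section{Introduction}
We study how much of the topology of a free boundary minimal hypersurface is controlled by its Morse index. The method of harmonic $1$-forms, developed by Ros \cite{Ros} and Savo \cite{Savo}, gives linear bounds with uniform constants, but in dimension $n$ it reaches only the cohomology in degrees $1$ and $n-1$. The covering method of Song \cite{Song} reaches every degree, but its constants depend on a bound for the volume. Our aim is a linear bound in every degree whose slope depends on neither the volume nor the ambient body.

\subsection{Free Boundary Minimal Hypersurfaces in Convex Bodies}
As in \cite{Sar}, a \emph{convex body} is a smooth compact domain $B\subset\R^{n+1}$ whose boundary has positive principal curvatures. A compact hypersurface $M^n\subset B$ with $\partial M=M\cap\partial B$ is a \emph{free boundary minimal hypersurface} if it has zero mean curvature and is orthogonal to $\partial B$ along $\partial M$. We consider embedded hypersurfaces. These have a global unit normal $N$, because $B$ is simply connected.

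\subsection{The Index and the Jacobi Spectrum}
Let $A$ be the shape operator of $M$, and let $\kappa>0$ be the normal curvature of $\partial B$ in the direction $N$. The second variation of volume is the quadratic form associated with
\[
Q(u,v)=\int_M\big(\la\nabla u,\nabla v\ra-|A|^2uv\big)-\int_{\partial M}\kappa\,uv .
\]
Its eigenvalues $\lambda_1(J)\le\lambda_2(J)\le\cdots$ are those of the Jacobi operator $J$ with a Robin boundary condition, and $\Ind(M)$ counts the negative ones. Since $Q(1,1)<0$, we always have $\Ind(M)\ge1$. We write $\lambda_m(\Delta_p)$ for the eigenvalues of the Hodge Laplacian on $p$-forms with absolute boundary conditions. The multiplicity of the eigenvalue zero is the Betti number $\beta^p=\dim H^p(M;\R)$.

\subsection{Earlier Work and Main Results}
Sargent \cite{Sar} proved that
\begin{equation}\label{sargent}
\lambda_j(J)\le\lambda_{\binom{n+1}{2}(j-1)+1}(\Delta_1),\qquad \beta^1\le\tbinom{n+1}{2}\Ind(M).
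\end{equation}
Independently, Ambrozio, Carlotto and Sharp \cite{ACS} obtained the second inequality in strictly two-convex domains, and its analogue for $\beta^{n-1}$ in strictly mean convex domains. For complete hypersurfaces the $1$-form method has recently been refined by Chodosh and Gianocca \cite{CG} and by J.~Li \cite{JLi}.

For the other degrees, Cordero-Misteli and Franz \cite{CF} adapted Song's argument to show that $\sum_p\beta^p\le C_\Lambda(1+\Ind(M))$ when $M$ is embedded, $n\le6$ and $\Vol(M)\le\Lambda$. Their constant depends on $\Lambda$ and on the ambient manifold. For closed hypersurfaces with $3\le n\le6$, Caniato \cite{Can} asks whether the total Betti number is bounded linearly by index plus volume, and he proves this for surfaces.

Our first result is a version of \eqref{sargent} in every degree.

\begin{thm}\label{ER}
There is an absolute constant $C\in\mathbb N$ with the following property. For each convex body $B\subset\R^{n+1}$, $3\le n\le6$, there is $C_B\in\mathbb N$ such that every embedded free boundary minimal hypersurface $M$ of $B$ satisfies
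\[
\lambda_j(J)<\lambda_{m(j)}(\Delta_p),\qquad m(j)=Cj+C_B,
\]
for all $j\ge1$ and all $0\le p\le n$.
\end{thm}

By Weyl's law, $m(j)$ cannot grow more slowly than linearly. In the next three statements $B$ and $M$ are as in Theorem \ref{ER}, $C$ is absolute, and $C_B$ depends only on $B$.

\begin{thm}[Index Bound]\label{IB}
We have $\displaystyle\sum_{p=0}^n\beta^p\le C\Ind(M)+C_B$.
\end{thm}

Both theorems rest on the following estimate.

\begin{thm}[Total Curvature Bound]\label{TC}
We have
\[
\int_M|A|^n\le C\Ind(M)+C_B,\qquad \Vol(M)^{n-1}\le C_B\Ind(M).
\]
\end{thm}

\begin{cor}\label{CW}
$M$ has the homotopy type of a CW complex with at most $C_B\Ind(M)$ cells. In particular, this number bounds the total Betti number over any field and the minimal number of generators of $\pi_1(M)$.
\end{cor}

Thus in a convex body the volume hypothesis of \cite{CF} can be dropped. One would like to have Theorem \ref{IB} with $C_B=0$ and for immersions, and we do not prove this. Unlike \eqref{sargent}, our estimates have non-explicit constants. They also stop at $n=6$, because they use the stable Bernstein theorem.

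The gap $h$ between two nearby sheets of $M$ nearly solves the Jacobi equation, a fact familiar from compactness theory \cite{Sharp,ACS2}. We test that equation against $h^{1-n}$. This bounds the total curvature by the number of places where the sheeted structure breaks down, however many sheets there are. We count those places by separating necks from regions where the index concentrates, in the spirit of \cite{Song,CF}. In place of a volume bound, we absorb a small multiple of the total curvature.

Section 2 fixes notation and recalls the results we use. Section 3 contains the estimate for the gap and the analysis of necks, and Section 4 the proofs of the main theorems. The appendix proves a Bernstein theorem in punctured Euclidean space.

\section{Notation and Conventions}
Throughout, $3\le n\le6$. The letters $c,C$ denote positive absolute constants and $C_B$ a constant depending on $B$; they may change from line to line. We work below a scale $s_0\le1$, which is chosen last and may depend on $B$ and on all the absolute parameters.

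We write $D$ for Euclidean derivatives and $\nabla$ for derivatives on $M$. The open Euclidean ball is $\BB(x,s)$, and for $x\in M$ we let $M(x,s)$ be the component of $M\cap\BB(x,s)$ containing $x$. A relatively open subset of $M$ is \emph{stable} if $Q\ge0$ on functions compactly supported in it. These functions need not vanish on $\partial M$.

Fix a smooth function $\sigma$ with $|D\sigma|\le1$ that equals the signed distance near $\partial B$, negative inside $B$. Along $\partial M$ the outward conormal is $\eta=D\sigma$, and $\kappa=D^2\sigma(N,N)$. The divergence theorem on $M$, applied to $|v|D\sigma$ and to $v^2(x-x_0)$ with $x_0\in B$, gives
\begin{equation}\label{trace}
\int_{\partial M}|v|\le\int_M|\nabla v|+C_B\int_M|v|,\qquad
\gamma^2\int_Mv^2\le\int_M|\nabla v|^2+\int_{\partial M}\kappa v^2,
\end{equation}
where $\gamma\in(0,1]$ depends only on $B$.

For $y\in B$, convexity gives $\la z-y,\eta\ra>0$ at each $z\in\partial M\setminus\{y\}$. So the downward gradient flow of $z\mapsto|z-y|^2$ preserves $M$, and only interior critical points enter the Morse theory of its sublevel sets. Its Hessian is positive wherever $|z-y||A|<1$.

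We use the following known results.
\begin{enumerate}[(I)]
\item\label{bern} A complete, connected, two-sided stable minimal immersion into $\R^{n+1}$, $3\le n\le6$, is a hyperplane. This is due to Chodosh and Li \cite{CL} for $n=3$, to Chodosh, Li, Minter and Stryker \cite{CLMS} for $n=4$, to Mazet \cite{Maz} for $n=5$, and to Hong, Li and Wang \cite{HLW} for $n=6$.
\item\label{allard} If minimal hypersurfaces, possibly with free boundary, converge as varifolds with multiplicity one to a smooth properly embedded one, then they converge smoothly \cite{All,GJ}; see also \cite{ACS2}.
\item\label{ss} For $n\le6$, a properly embedded stable minimal hypersurface of finite volume in a punctured ball has a removable singularity at the puncture \cite{SS}.
\item\label{ms} On a minimal hypersurface, $\|v\|_{n/(n-1)}\le C(\int|\nabla v|+\int_{\partial}|v|)$ for compactly supported $v$ \cite{MS}.
\item\label{clr} If $\mathfrak t[v]=\int_M(|\nabla v|^2+av^2)$, $a>0$, satisfies $\|v\|_{2n/(n-2)}^2\le S\,\mathfrak t[v]$ on $H^1(M)$, and $W\ge0$, then $\mathfrak t[v]-\int Wv^2$ has index at most $CS^{n/2}\int W^{n/2}$ \cite{LY,FLS}.
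\end{enumerate}

Several proofs are by contradiction, along sequences of bodies and hypersurfaces rescaled from scales at most $s_0$. Since $s_0$ may be taken as small as we like for each body, we can assume that the rescaled bodies converge smoothly to $\R^{n+1}$ or to a half-space $H$. This is why the resulting constants are absolute.

Where $|A|$ stays bounded, elliptic estimates give smooth pointed subsequential limits. A connected limit with an interior point on $\partial H$ lies in $\partial H$. A limit with boundary meets $\partial H$ orthogonally and can be doubled by reflection. Doubling preserves stability, as one sees by splitting a function into even and odd parts.

A complete flat limit is a hyperplane, or a half-hyperplane orthogonal to $\partial H$. We call both \emph{planes}. A plane with one point removed is simply connected, since $n\ge3$, so sheets converging to it are single-valued graphs over its compact subsets. By embeddedness, all planes arising from the same sequence are parallel.

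\section{Preliminary Estimates}
\subsection{Two Length Scales}
For a small absolute constant $c_0\in(0,1)$, put
\[
r(x)=\sup\{s\le s_0:\ |A|\le c_0/s\text{ on }M(x,s)\}.
\]
We call $M(x,r(x))$ the \emph{sheet} of $x$. Since $\partial M$ is convex in $M$, the sheet is a geodesically convex graph of small slope over a domain in $T_xM$. It meets each ball contained in $\BB(x,r(x))$ in a connected set, and $cs^n\le\Vol M(x,s)\le Cs^n$ for $s\le r(x)$.

Let $f(x)>0$ be the supremum of those $s\le r(x)$ for which
\begin{itemize}
\item $M\cap\BB(x,s)=M(x,s)$, and
\item either $\BB(x,s)\subset B$, or $|\la N,D\sigma\ra|\le\frac12$ on $M(x,s)$.
\end{itemize}
The second condition makes $\partial B$ count as another sheet when $M$ runs parallel to it. These conditions pass to smaller balls centred on $M$, so $f$ is $1$-Lipschitz for the Euclidean distance. Also $|A|\le1/f$.

\begin{lem}\label{curv}
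If $s\le s_0$ and $M(x,s)$ is stable, then $r(x)\ge s/C_1$, with $C_1$ absolute. Moreover, there is a set $P\subset M$ of at most $\Ind(M)$ points such that
\begin{equation}\label{rP}
r(x)\ge c\min\{\dist(x,P),s_0\}\qquad\text{for all }x\in M.
\end{equation}
\end{lem}

\begin{proof}
If the first assertion failed, we could rescale at a maximum point of $(s-|z-x|)|A|(z)$ on $M(x,s)$. After doubling if necessary, the limit would be complete, two-sided, stable and not flat, contrary to (\ref{bern}).

Now consider the balls $\BB(x,s)$, with $x\in M$ and $s\le s_0$, in which $M$ is unstable. Choose disjoint ones successively, each time with radius at most twice the infimum of the radii still available. The process stops after at most $\Ind(M)$ steps. Let $P$ be the set of centres. Every unstable ball $\BB(x,s)$ meets a chosen ball of radius at most $2s$, so $\dist(x,P)\le3s$. This proves \eqref{rP}.
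\end{proof}

Say that $z\in M$ is \emph{adjacent} to $x$ if some path from $x$ to $z$ in $B\cap\BB(x,20f(x))$ meets $M$, before it reaches $z$, only in the sheet of $x$. This includes $z=x$. Given a large constant $L$, call $x$ \emph{good} if $r(z)\ge Lf(x)$ for every $z$ adjacent to $x$, and \emph{bad} otherwise.

Let $X$ be a maximal set of bad points for which the balls $\BB(x,f(x)/10)$ are disjoint. We will bound the total curvature by $\#X$, and then $\#X$ by the index.

\subsection{The Gap Between Sheets}
We need normal curves that respect $\partial B$. Let $\chi$ be a cutoff supported in a collar of $\partial B$ and equal to $1$ near $\partial B$. For small $v$ put
\[
\Psi(x,v)=x+v+q(x,v),\qquad q=\chi(x)\big(\sigma(x)+\la D\sigma(x),v\ra-\sigma(x+v)\big)D\sigma(x+v).
\]
Then $q=O(|v|^2)$, and for $x$ near $\partial B$,
\begin{equation}\label{Psi}
\sigma(\Psi(x,v))=\sigma(x)+\la D\sigma(x),v\ra.
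\end{equation}
Define
\[
h_\pm(x)=\sup\{s\le10f(x):\ \Psi(x,\pm tN(x))\in B\setminus M\text{ for }0<t<s\},\qquad h=\min\{h_+,h_-\}.
\]

\begin{lem}\label{good}
Given $\varepsilon>0$, there is $L$ such that, for small $s_0$, the following hold at every good point $x$.
\begin{enumerate}[\upshape(a)]
\item $f/2\le h\le2f$.
\item If $h_\pm(x)\ge9f(x)$, then $h_\pm>8f$ near $x$.
\item If $h_\pm(x)<9f(x)$, then near $x$ the function $h_\pm$ is smooth and $|\nabla h_\pm|+h_\pm|A|\le\varepsilon$. The map $\Psi(\cdot,\pm h_\pm N)$ parametrizes either an open part of $M$, taking boundary to boundary, or an open part of $\partial B$.
\end{enumerate}
\end{lem}

\begin{proof}
Rescale so that $f(x)=1$ and let $L\to\infty$. The sheets of $x$ and of the points adjacent to $x$ converge to parallel planes. So for large $L$ they are as flat and as nearly parallel in $\BB(x,20f(x))$ as we wish.

If this ball meets $\partial B$, the sheet of $x$ is nearly parallel or nearly orthogonal to $\partial B$. In the parallel case $\dist(x,\partial B)\ge f(x)$, by the definition of $f$. In the orthogonal case, the gradient line of $\sigma|_M$ from $x$ reaches $\partial M$ within length $2|\sigma(x)|$, and $\la N,D\sigma\ra$ vanishes there. Hence $|\la N,D\sigma\ra|\le|\sigma|/(20f)$ at and near $x$. By \eqref{Psi}, in this case the normal curves stay in $B$ for $t\le10f$, and they meet $\partial B$ only if they start on $\partial M$, in which case they lie in $\partial B$. In all cases $h\ge f/2$.

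Since $f(x)<r(x)$, either a point of another sheet lies at distance $f(x)$ from $x$, or we are in the parallel case with $\dist(x,\partial B)=f(x)$. Such a point of another sheet is adjacent to $x$. So one of the two normal curves meets $M$ or leaves $B$ before time $2f(x)$. This proves (a).

Part (b) holds because $M$ is closed. In (c), the curve ends at a point adjacent to $x$ or, in the parallel case, at a point of $\partial B\setminus M$. It arrives there almost orthogonally, and the implicit function theorem gives the assertion.
\end{proof}

\begin{lem}\label{jac}
Let $g$ be one of $h_\pm$, on an open set where Lemma \ref{good}(c) applies, and put $\omega=|\nabla\log g|+|A|+\gamma$. If $s_0$ is small, every Lipschitz function $\zeta\ge0$ supported in this set satisfies
\[
Q(g,\zeta)\ge-C\varepsilon\int_M g\,\omega\,\big(|\nabla\zeta|+\omega\zeta\big).
\]
\end{lem}

\begin{proof}
Reversing $N$ if necessary, take $g=h_+$. Write $s=g$ and $\xi=\nabla g$. The differential of $\Psi(\cdot,gN)$ is
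\[
e\longmapsto e-sAe+\la\xi,e\ra N+q_x(e)+q_v\big(\la\xi,e\ra N-sAe\big),
\]
with the derivatives of $q$ taken at $(x,sN)$. Its Jacobian $\mathcal L$ is a smooth function of $x$, $N$ and the three small quantities $s$, $sA$, $\xi$. If these are regarded as independent variables, the part of $\mathcal L$ that involves $q$ vanishes at $s=0$. Put $w=q_{vv}(x,0)(N,N)$ and $\tau=|\xi|+s|A|$. As $\operatorname{tr}A=0$, Taylor's formula gives
\[
\mathcal L=1+\tfrac12\big(|\xi|^2-s^2|A|^2\big)+s\la w,\xi\ra+\tfrac12s^2\dv_Mw+\mathcal R,
\]
where, viewing $\mathcal R$ as a function of $(x,s,\xi)$,
\[
|\mathcal R_\xi|\le C\tau^2+C_Bs(\tau+s),\qquad s|\mathcal R_s|\le C\tau^3+C_Bs(\tau+s)^2 .
\]
We have $\tau\le\min\{\varepsilon,g\omega\}$ and $\tau+s\le g\omega/\gamma$. So $|\mathcal R_\xi|\le C\varepsilon g\omega$ and $|\mathcal R_s|\le C\varepsilon g\omega^2$ for small $s_0$.

The terms containing $w$ add up to $\frac12\dv_M(g^2w)$. Differentiating \eqref{Psi} twice shows that $\la w,\eta\ra=-\kappa$ on $\partial M$. Therefore the derivative at $t=0$ of the volume of the graph of $g+t\zeta$ is
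\[
Q(g,\zeta)+\int_M\big(\la\mathcal R_\xi,\nabla\zeta\ra+\mathcal R_s\zeta\big).
\]
If the graph lies in $M$, this derivative is zero, because the variation keeps the boundary on $\partial B$. If the graph lies in $\partial B$, it is nonnegative, because a convex hypersurface is being moved outwards.
\end{proof}

\begin{prop}\label{thin}
For a suitable absolute choice of $\varepsilon$ and $L$,
\[
\int_M|A|^n\le C_2\,\#X,\qquad \Vol(M)^{n-1}\le C_B\,\#X,
\]
with $C_2$ absolute.
\end{prop}

\begin{proof}
Let $\mathcal B$ be the set of bad points and put $\varphi=\min\{1,(4\dist(\cdot,\mathcal B)/f-1)_+\}$. Then $\varphi$ is supported in the interior of the set of good points, and $|\nabla\varphi|\le C/f$. If $\varphi(z)<1$, then by the maximality of $X$ and the Lipschitz property of $f$ there is $x\in X$ with $|z-x|\le2f(x)$ and $f(z)\ge f(x)/2$. For fixed $x$, such points $z$ are covered by at most $C$ balls of radius $f(x)/2$, in each of which $M$ is a single graph. Hence
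\begin{equation}\label{cut}
\int_{\{\varphi<1\}}f^{-n}\le C\,\#X .
\end{equation}

Near the support of $\varphi$ set
\[
u_\pm=h_\pm^{2-n},\quad u=h^{2-n},\quad G_\pm=(u_\pm-\tfrac14u)_+,\quad Y_\pm=\nabla\log h_\pm,\quad Y=\nabla\log h .
\]
Where $G_\pm>0$ we have $h_\pm<4h\le8f$. By Lemma \ref{good}, $\zeta_\pm=\varphi^2G_\pm/h_\pm$ is therefore admissible in Lemma \ref{jac}. We compute
\[
-Q(h_\pm,\zeta_\pm)=\int_M\varphi^2\Big(G_\pm\big(|Y_\pm|^2+|A|^2\big)-\la Y_\pm,\nabla G_\pm\ra\Big)-2\int_M\varphi G_\pm\la Y_\pm,\nabla\varphi\ra+\int_{\partial M}\kappa\varphi^2G_\pm .
\]
On $\{G_\pm>0\}$ we have $u/4<u_\pm\le u$, and so
\[
-\la Y_\pm,\nabla G_\pm\ra=(n-2)\big(u_\pm|Y_\pm|^2-\tfrac14u\la Y_\pm,Y\ra\big)\ge(n-2)\big(\tfrac12u_\pm|Y_\pm|^2-\tfrac18u|Y|^2\big).
\]
Let $Z^2$ be the sum of $|Y_\pm|^2$ over the signs with $G_\pm>0$. At almost every point, one sign has $u_\pm=u$, $Y_\pm=Y$ and $G_\pm=\frac34u$. Thus the sum of the last display over those signs is at least $\frac14\sum u_\pm|Y_\pm|^2\ge\frac1{16}uZ^2$.

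Write $I=\int_M\varphi^2u(Z^2+|A|^2+\gamma^2)$ and $K=\int_Mu|\nabla\varphi|^2$. Adding the two inequalities given by Lemma \ref{jac}, we obtain
\[
\int_M\varphi^2u\big(Z^2+|A|^2\big)+\int_{\partial M}\kappa\varphi^2u\le C\varepsilon I+C\sqrt{IK}.
\]
The second inequality in \eqref{trace}, with $v=\varphi\sqrt u$, bounds $\gamma^2\int\varphi^2u$ by $CK$ plus $C$ times the left side. Hence $I\le C\varepsilon I+C\sqrt{IK}+CK$. We now fix $\varepsilon$ small, and with it $L$, to get $I\le CK$. By Lemma \ref{good}(a) and \eqref{cut}, $K\le C\,\#X$. Using \eqref{cut} again on $\{\varphi<1\}$,
\[
\int_Mf^{2-n}\big(|A|^2+\gamma^2\big)\le C\,\#X .
\]
Since $|A|\le1/f$, the first assertion follows.

For the second, take a maximal disjoint family of balls $\BB(x_i,f(x_i)/10)$ centred on $M$. The balls $\BB(x_i,f(x_i)/2)$ cover $M$, so $\int_Mf\le C\sum f(x_i)^{n+1}\le C_B$. H\"older's inequality then gives
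\[
\Vol(M)^{n-1}\le\Big(\int_Mf\Big)^{n-2}\int_Mf^{2-n}\le C_B\,\#X.\qedhere
\]
\end{proof}

\subsection{Necks}
If $x$ is bad, some $z\in M\cap\BB(x,20f(x))$ has $r(z)<Lf(x)$. By \eqref{rP}, there is an absolute constant $C_3\ge4$ such that
\begin{equation}\label{nearP}
x\text{ bad and }f(x)\le s_0/C_3\quad\Longrightarrow\quad\dist(x,P)\le(C_3-2)f(x).
\end{equation}
The next lemma shows that a nearly flat annular region contains few points of $X$, however long it is and however many sheets it has.

\begin{lem}\label{neck}
There is an absolute $\delta\in(0,1)$ with the following property. Let $y\in M$ and $0<\rho_0<\rho_1\le s_0$, and suppose that $|z-y||A|(z)\le\delta$ whenever $\rho_0\le|z-y|\le\rho_1$. Then at most $C$ points $x\in X$ satisfy $|x-y|\le C_3f(x)$ and $\rho_0\le f(x)\le\rho_1$.
\end{lem}

\begin{proof}
Each dyadic range of values of $f$ accounts for at most $C$ such points. So it suffices to count those with $\rho_0/\delta\le f(x)\le\delta\rho_1$, which we call \emph{deep}. A \emph{piece} is a component of $M\cap\BB(y,\rho_1)$.

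\emph{Step 1. For $\rho_0<t<\rho_1$, each piece meets $\BB(y,t)$ in a connected or empty set.} The critical points of $|z-y|^2$ outside $\BB(y,t)$ are nondegenerate minima. Under the downward flow, each point of a piece either enters a component of $M\cap\BB(y,t)$ or converges to one of these minima. The corresponding basins are open and disjoint, so the piece is a single basin.

\emph{Step 2.} Call a piece \emph{tame} if $(\rho_1-|z-y|)|A|(z)\le4$ on it. \emph{A piece that is not tame contains a point $z\in\BB(y,\rho_0)$ with $|A|(z)\ge c/\rho_0$.} Indeed, let $z$ maximize this expression and put $t=1/|A|(z)$. Then $|A|\le2/t$ on $M(z,2t)$, so elliptic estimates give $|A|\ge1/(2t)$ on $M(z,ct)$. This set contains a point $z'$ with $|z'-y|\ge\max\{|z-y|,ct/4\}$. If $\delta<c/8$, the hypothesis forces $|z'-y|<\rho_0$, which proves the claim.

On a tame piece, $r\ge c\rho_1$ within $\BB(y,\rho_1/4)$. A deep point is bad, so for small $\delta$ some point adjacent to it lies on a piece that is not tame.

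\emph{Step 3. For small $\delta$, the piece $\Sigma$ containing a deep point $x$ has $\dist(y,\Sigma)\ge cf(x)$.} Otherwise take a sequence with $\delta\to0$ and $\dist(y,\Sigma)/f(x)\to0$, normalized by $y=0$ and $f(x)=1$. Then $\rho_0\to0$, $\rho_1\to\infty$, and $|A|\to0$ locally away from $0$. By Step 2, the curvature blows up at $0$. In particular $x$ stays away from $0$.

The sheet through $x$ extends to a graph converging to a plane $\Pi$ away from $0$. If $0\notin\Pi$, the component of $M\cap\BB(0,C_3+1)$ through $x$ stays away from $0$. By Step 1 so does $\Sigma$, contrary to assumption. Hence $0\in\Pi$.

Because $f(x)=1$, every other sheet converges to a parallel plane at distance at least $1$ from $\Pi$. For the same reason, if $\Pi$ is parallel to the limiting boundary then it is at distance at least $1$ from it. So the convergence has multiplicity one in $\BB(0,\frac12)\setminus\{0\}$. No volume concentrates at $0$: the divergence theorem applied to the fields $z$ and $D\sigma$ gives
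\[
\Vol(M\cap\BB(0,t))\le Ct\,\mathcal H^{n-1}(M\cap\partial\BB(0,t))\le Ct^n
\]
for each fixed small $t$, far enough along the sequence. By (\ref{allard}) the convergence is smooth near $0$, a contradiction.

\emph{Step 4. For small $\delta$, at most two pieces contain deep points.} Suppose three do. Choose a deep point on each, and rescale so that the largest of the three values of $f$ is $1$. By Steps 2 and 3, these pieces miss $\BB(y,\rho_0)$ and are tame. By Step 1, each meets $U=B\cap\BB(y,C_3+21)$ in a single graph. As $\delta\to0$ these graphs converge to parallel, possibly equal, planes. So for small $\delta$ they are linearly ordered in $U$, and the middle one, $\Sigma'$, separates $y$ from one of the others. Let $x$ be the chosen deep point on that other piece.

A piece that is not tame meets $U$ in a connected set containing a point of $\BB(y,\rho_0)$. It therefore lies on the same side of $\Sigma'$ as $y$, and none of its points is adjacent to $x$. This contradicts Step 2.

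Finally, by Step 3 all deep points on a given piece $\Sigma$ have $f(x)$ comparable to $\dist(y,\Sigma)$, so there are at most $C$ of them.
\end{proof}

We also need a criterion for the hypothesis of Lemma \ref{neck}.

\begin{lem}\label{flat}
For every $E>0$ there is $R\ge4$ such that the following holds for small $s_0$. Let $y\in P$ and $s>0$ satisfy
\begin{enumerate}[\upshape(i)]
\item $R^3s\le s_0$, and neither $\dist(y,\partial B)$ nor any $|y-y'|$, $y'\in P$, lies in $[R^{-3}s,R^3s]$;
\item $M\cap\{s/R<|z-y|<Rs\}$ is stable;
\item $\int_{M\cap\{2^{-\ell}s<|z-y|<2^\ell s\}}|A|^n\le E\ell$ for all integers $1\le\ell\le\log_2R$.
\end{enumerate}
Then $|z-y||A|(z)\le\delta$ whenever $s/2\le|z-y|\le s$.
\end{lem}

\begin{proof}
Otherwise let $R\to\infty$, normalize $y=0$ and $s=1$, and take a pointed limit at points where the conclusion fails. By (i) and \eqref{rP}, $|z||A|\le C$ on the annulus in (ii). Also by (i), the limiting body is $\R^{n+1}$ or a half-space with $0$ on its boundary. After doubling if necessary, the limit satisfies the hypotheses of Proposition \ref{punct}, with $2E$ in place of $E$. Its local sheets are disjoint or coincide, by embeddedness and the maximum principle. But the limit is not flat, which contradicts that proposition.
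\end{proof}

\section{Proofs of Main Theorems}
\subsection{Total Curvature Bound}
\begin{proof}[Proof of Theorem \ref{TC}]
Write $k=\Ind(M)$. By Proposition \ref{thin}, and since $k\ge1$, it suffices to prove that $\#X\le Ck+C_B$.

Put $s_m=2^{-m}s_0$, and choose $P_0\subset P_1\subset\cdots$, where $P_m$ is a maximal $s_m$-separated subset of $P$. A \emph{node} is a pair $(y,m)$ with $y\in P_m$. Call it \emph{flat} if $|z-y||A|\le\delta$ on $M\cap\{s_{m+1}\le|z-y|\le s_m\}$. Let $F$ be the number of nodes that are not flat.

At most $C_B$ points of $X$ have $f>s_0/C_3$. By \eqref{nearP}, every other $x\in X$ can be assigned to a node $(y,m)$ with $s_{m+1}<f(x)\le s_m$ and $|x-y|\le C_3f(x)$. Each node receives at most $C$ points. Group the flat nodes with a given centre into maximal runs of consecutive levels. There are at most $k+F$ runs in total. By Lemma \ref{neck}, each run receives at most $C$ points; for an infinite run, take $\rho_0<\min f$. Hence
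\begin{equation}\label{XF}
\#X\le C_4(k+F)+C_B,
\end{equation}
with $C_4$ absolute.

Set $E=14C_2C_4$ and take $R$ from Lemma \ref{flat}. Both are absolute. A node that is not flat violates one of (i)--(iii) with $s=s_m$, and we count these violations in turn.

\emph{Nodes violating (i).} Fix an integer $a$ with $2^a\ge8R^3$. For each $y$, at most $C$ levels have $m<a$ or $\dist(y,\partial B)\in[R^{-3}s_m,R^3s_m]$. Suppose instead that $m\ge a$ and that $|y-y'|$ lies in this interval for some $y'\in P$. Choose $y''\in P_{m+a}$ within $s_{m+a}$ of $y'$. Then $0<|y-y''|<s_{m-a}$, so $y$ and $y''$ are not both in $P_{m-a}$. Thus one of them first enters the sets $P_i$ at a level in $(m-a,m+a]$, and we charge the node to that point. Each point of $P$ is charged at most $C$ times, since $P_m$ is $s_m$-separated. So at most $Ck$ nodes violate (i).

For the remaining nodes, consider the shells $S(y,m)=\{s_m/R<|z-y|<Rs_m\}$. Shells with different centres are disjoint. Indeed, suppose that $S(y,m)$ meets $S(y',m')$, with $y\ne y'$ and $m\le m'$. Then $|y-y'|\le2Rs_m$, so (i) gives $|y-y'|<R^{-3}s_m$. Both points lie in $P_{m'}$, so $s_{m'}<R^{-3}s_m$. Hence $S(y',m')\subset\BB(y,2R^{-2}s_m)$, which misses $S(y,m)$.

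\emph{Nodes satisfying (i) but not (ii).} Each shell meets at most $C$ others, and at most $k$ disjoint shells can be unstable. So there are at most $Ck$ such nodes.

\emph{Nodes satisfying (i) but not (iii).} Fix $y$. To each such level $m$ attach an interval $[m-\ell,m+\ell]$ for which (iii) fails. Choose a disjoint subfamily whose triples cover all these levels. A chosen interval accounts for at most $7\ell$ levels, and the corresponding annulus has total curvature greater than $E\ell$. These annuli are disjoint, also for different centres. So there are at most $\frac7E\int_M|A|^n$ such nodes.

Combining these counts with Proposition \ref{thin} gives $F\le Ck+7C_2E^{-1}\#X$. By \eqref{XF} and the choice of $E$, we obtain $\#X\le Ck+C_B+\frac12\#X$, as required.
\end{proof}

\subsection{Eigenvalue Relationship}
For $\lambda\ge0$, let $\cN_J(\lambda)$ be the number of eigenvalues of $J$ that are less than $\lambda$, and let $\cN_p(\lambda)$ be the number of eigenvalues of $\Delta_p$ that are at most $\lambda$.

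\begin{lem}\label{upper}
$\cN_p(\lambda)\le C\int_M|A|^n+C(\lambda+C_B)^{n/2}\Vol(M)$.
\end{lem}

\begin{proof}
Let $\alpha$ be a $p$-form with $\iota_\eta\alpha=0$ on $\partial M$. In the integrated Weitzenb\"ock formula \cite[Section 2.1]{Sch}, the boundary term is nonnegative because $\partial M$ is convex. By the Gauss equation, the curvature term is at least $-C|A|^2|\alpha|^2$. Viewing $\alpha$ as a map into $\Lambda^p\R^{n+1}$, we also have $|D\alpha|^2\le|\nabla\alpha|^2+C|A|^2|\alpha|^2$. Hence
\[
\int_M\big(|d\alpha|^2+|d^*\alpha|^2\big)\ge\int_M\big(|D\alpha|^2-C|A|^2|\alpha|^2\big).
\]
So $\cN_p(\lambda)$ is at most $\binom{n+1}{p}$ times the index of $\int_M\big(|\nabla v|^2-(C|A|^2+\lambda+1)v^2\big)$ on $H^1(M)$. Applying (\ref{ms}) and the first inequality in \eqref{trace} to $|v|^{2(n-1)/(n-2)}$ gives
\[
\|v\|_{2n/(n-2)}^2\le C\int_M\big(|\nabla v|^2+C_Bv^2\big).
\]
The lemma now follows from (\ref{clr}).
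\end{proof}

For the lower bound we count critical points in the manner of Chern and Lashof \cite{ChL}. A point $x\in M$ is critical for $|\cdot-y|^2$ exactly when $y=x+sN(x)$ for some $s$. The Hessian there is $2(I-sA)$, and the map $(x,s)\mapsto x+sN(x)$ has Jacobian $|\det(I-sA)|$.

\begin{lem}\label{lower}
If $\lambda\ge C_B$, then $\lambda^{n/2}\Vol(M)\le C\cN_J(\lambda)+C\int_M|A|^n$.
\end{lem}

\begin{proof}
Put $\rho=C_5\lambda^{-1/2}$, with $C_5$ a large absolute constant. By hypothesis we may assume that $\rho\le s_0$ is small in terms of $B$. For $y\in B$, let $\nu(y)$ be the number of components of $M\cap\BB(y,2\rho)$ that meet $\BB(y,\rho)$.

Each such component contains a set $M(x,\rho)$, and it supports a function with $Q(v,v)<\lambda\int v^2$. This is clear if $M(x,\rho)$ is unstable. Otherwise $r(x)\ge\rho/C_1$ by Lemma \ref{curv}, and $v=(\rho/C_1-|z-x|)_+$ on the sheet of $x$ works if $C_5$ is large. The balls of radius $2\rho$ centred on any translate of $4\rho\,\mathbb Z^{n+1}$ are disjoint. Averaging over translates gives
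\[
\int_B\nu\le(4\rho)^{n+1}\cN_J(\lambda).
\]

For almost every $y$, the function $|\cdot-y|^2$ is Morse. Let $\mu_0(y)$ count its local minima in $\BB(y,\rho)$, and let $\mu_1(y)$ count its critical points of index one in $\BB(y,2\rho)$. The Morse inequalities on each component give $\mu_0\le\nu+\mu_1$. At a critical point of index one $|s||A|\ge1$, so the area formula yields $\int_B\mu_1\le C\rho^{n+1}\int_M|A|^n$. Therefore
\begin{equation}\label{mu}
\int_B\mu_0\le C\rho^{n+1}\Big(\cN_J(\lambda)+\int_M|A|^n\Big).
\end{equation}

Let $M'$ be the set of $x\in M$ for which one of the two segments $\{x\pm sN:0<s<\rho\}$ lies in $B$. By Taylor's formula for $\sigma$, points outside $M'$ satisfy $\sigma>-t$ and $|\la N,D\sigma\ra|<\frac12$, where $t=C_B\rho^2$. Apply the divergence theorem to $(\sigma+t)_+D\sigma$, and use $D^2\sigma\ge0$ near $\partial B$ together with \eqref{trace}. This gives
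\[
\tfrac34\Vol(M\setminus M')\le\int_{\{\sigma>-t\}}|\nabla\sigma|^2\le t\,\mathcal H^{n-1}(\partial M)\le C_B\rho^2\Vol(M).
\]
So $\Vol(M')\ge\frac12\Vol(M)$. If $x\in M'$ and $|A|(x)\le1/(2\rho)$, then $I-sA\ge\frac12I$ along its segment. Hence
\[
\int_B\mu_0\ge2^{-n}\rho\Big(\tfrac12\Vol(M)-(2\rho)^n\int_M|A|^n\Big).
\]
Comparing with \eqref{mu} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ER}]
Since $n-1\ge2$, Theorem \ref{TC} and Young's inequality show that any term of the form $C_B\Vol(M)$ is at most $\Ind(M)$ plus a constant depending on $B$. Also $\Ind(M)\le\cN_J(\lambda)$ for $\lambda\ge0$. Combining Lemma \ref{upper} with Theorem \ref{TC}, and with Lemma \ref{lower} when $\lambda$ is large, we obtain
\begin{equation}\label{count}
\cN_p(\lambda)\le C\cN_J(\lambda)+C_B\qquad\text{for all }\lambda\ge0 .
\end{equation}
Take the constants in \eqref{count} to be integers, and put $m=Cj+C_B$ and $\lambda=\lambda_m(\Delta_p)$. Then $\cN_p(\lambda)\ge m$, so $\cN_J(\lambda)\ge j$. That is, $\lambda_j(J)<\lambda$.
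\end{proof}

\subsection{Index Bound}
\begin{proof}[Proof of Theorem \ref{IB}]
We have $\cN_p(0)=\beta^p$ and $\cN_J(0)=\Ind(M)$. Now sum \eqref{count} over $p$, with $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CW}]
By the area formula and Theorem \ref{TC}, the average over $y\in B$ of the number of critical points of $|\cdot-y|^2$ is at most
\[
\frac1{|B|}\int_M\int_{|s|\le\operatorname{diam}B}|\det(I-sA)|\,ds\le C_B\int_M\big(1+|A|^n\big)\le C_B\Ind(M).
\]
Choose an interior point $y$ for which the function is Morse and has at most this many critical points. Its gradient points outwards along $\partial M$, so $M$ has the homotopy type of a complex with one cell for each critical point.
\end{proof}

\begin{rmk}
The first inequality in Theorem \ref{TC} can be reversed; compare the upper bounds of Lima \cite{Lima}. By \eqref{trace}, $Q(v,v)\ge\int_M\big(\frac12|\nabla v|^2-(|A|^2+C_B)v^2\big)$. So (\ref{clr}) gives $\Ind(M)\le C\int_M|A|^n+C_B\Vol(M)$, and the volume bound lets us absorb the last term. Thus, once the index is large in terms of $B$, the ratio of index to total curvature lies between two positive absolute constants.
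\end{rmk}

\appendix
\section{A Bernstein Theorem in Punctured Space}
The limits in Lemma \ref{flat} may be singular at the origin, and a priori they need not have locally finite volume. So (\ref{bern}) and (\ref{ss}) do not apply to them directly. The proof below uses the integral estimate of Schoen, Simon and Yau \cite{SSY} and, for $n=6$, a local form of the harmonic function argument of Cao, Shen and Zhu \cite{CSZ}.

\begin{prop}\label{punct}
Let $3\le n\le6$, and let $\Sigma$ be a connected, two-sided, stable minimal hypersurface immersed in $\R^{n+1}\setminus\{0\}$, any two of whose local sheets through a common point coincide. Suppose that $\Sigma$ is complete in the metric $\hat g=|z|^{-2}g_\Sigma$, that $|z||A|$ is bounded, and that
\[
\int_{\Sigma\cap\{2^{-\ell}<|z|<2^\ell\}}|A|^n\le E\ell\qquad\text{for all integers }\ell\ge1 .
\]
Then $A\equiv0$.
\end{prop}

\begin{proof}
Constants $C'$ may depend on $\Sigma$ and on the parameter $\tau$ below. Elliptic estimates show that $|z|^2|\nabla A|$ is bounded and that $\hat g$ has bounded geometry. Fix $z_0\in\Sigma$. Let $\Sigma(t,R)$ be the component of $\Sigma\cap\{t<|z|<R\}$ containing $z_0$, and put $\Sigma_R=\bigcup_t\Sigma(t,R)$.

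\emph{Step 1. A consequence of stability.} Suppose that $w\ge0$, that $w^2$ is smooth, and that
\[
\tfrac12\dv\nabla w^2\ge(1+\theta)|\nabla w|^2-|A|^2w^2
\]
for some $\theta\in(0,1)$. If $(a-1)^2<\theta$, then for compactly supported $\chi$,
\begin{equation}\label{kato}
\int|A|^2w^{2a}\chi^2\le\int|\nabla(\chi w^a)|^2\le C(a,\theta)\int w^{2a}|\nabla\chi|^2 .
\end{equation}
To see this, replace $w$ by $(w^2+\epsilon)^{1/2}$, which satisfies the same inequality. Then $v=w^a$ satisfies $v\dv\nabla v\ge(1-\frac{1-\theta}{a})|\nabla v|^2-a|A|^2v^2$. Multiply by $\chi^2$, integrate, and apply stability to $\chi v$. Since $2-\frac{1-\theta}a>a$, the term $\int\chi^2|\nabla v|^2$ can be absorbed. Now let $\epsilon\to0$.

By Simons' identity this applies to $w=|A|$ with $\theta=2/n$. By Bochner's formula it applies to $w=|\nabla u|$, for harmonic $u$, with $\theta=1/(n-1)$.

\emph{Step 2. Quadratic growth.} For small $\tau>0$, let $U_\tau$ be the closed $\hat g$-neighbourhood of radius $1/\tau$ of $\{|z||A|\ge\tau\}$. Each point of the latter set is the centre of a unit $\hat g$-ball of total curvature at least $1/C'$. Since $\log|z|$ is $1$-Lipschitz for $\hat g$, a covering argument gives
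\begin{equation}\label{Utau}
\Vol_{\hat g}\big(U_\tau\cap\{2^{-\ell}\le|z|\le2^\ell\}\big)\le C'\ell .
\end{equation}
Let $\Lambda\ge16$ be a large absolute constant, to be fixed in Step 4. For small $\tau$ and $z_1\notin U_\tau$, the component of $\Sigma\cap\{|z_1|/\Lambda<|z|<\Lambda|z_1|\}$ through $z_1$ is, after scaling, the part in that shell of a graph of small $C^2$ norm over a hyperplane. This follows by compactness, since a punctured hyperplane is simply connected. On such a graph, each level set of $|z|$ is a single sphere, a point, or empty.

Consider the union of those components of level sets of $|z|$ in $\Sigma(2^{-\ell},2^\ell)$ that are not contained in $U_\tau$. It is open, and we call its components \emph{tubes}. By the local description, a tube contains exactly one level component for each radius in some interval. So its $\hat g$-volume is at most $C\ell$.

A tube other than all of $\Sigma(2^{-\ell},2^\ell)$ has a frontier point in $U_\tau$. If its extreme radii have ratio at most $4$, it lies in $U_{\tau/2}$. Otherwise it contains a part of $U_{\tau/2}$ of $\hat g$-volume at least $c$, so by \eqref{Utau} there are at most $C'\ell$ tubes of this second kind. It follows that
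\begin{equation}\label{quad}
\Vol_{\hat g}\Sigma(2^{-\ell},2^\ell)\le C'\ell^2 .
\end{equation}
By completeness and bounded geometry, each $\Sigma(t,R)$ is therefore relatively compact.

\emph{Step 3. The case $n\le5$.} The exponent $a=(n-2)/2$ satisfies $(a-1)^2<2/n$. Apply \eqref{kato} to $w=|A|$, with $\chi^{n/2}$ in place of $\chi$. H\"older's inequality gives $\int|A|^n\chi^n\le C\int|\nabla\chi|^n$. The right side is conformally invariant. Take $\chi=(1-|\log_2|z||/\ell)_+$ on $\Sigma(2^{-\ell},2^\ell)$ and zero elsewhere. By \eqref{quad} the right side is at most $C'\ell^{2-n}$, which tends to zero. Hence $A\equiv0$.

\emph{Step 4. The case $n=6$.} We claim that
\begin{equation}\label{bdry}
\mathcal H^5(\partial\Sigma_R)\le C'R^5\qquad\text{along a sequence of regular values }R\to\infty .
\end{equation}
By \eqref{Utau} and the coarea formula, there are arbitrarily large regular values $R$ with $\mathcal H^5(U_\tau\cap\{|z|=R\})\le C'R^5$. If $\partial\Sigma_R\subset U_\tau$, then $R$ is as required.

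Otherwise rescale so that $R=1$, and let $\Gamma$ be the graph from Step 2 through a point of $\partial\Sigma_1\setminus U_\tau$. On $\Sigma_\Lambda$ define $v=\min\{(|z|-1)_+,1\}$ on $\Gamma$ and $v=0$ elsewhere. Exhaust $\Sigma_\Lambda$ by smooth compact domains containing the support of $\nabla v$, and let $u_i$ be the harmonic functions on these domains with boundary values $v$. They converge, locally smoothly and in energy, to a harmonic function $0\le u\le1$ with $\mathcal E=\int|\nabla u|^2\le C$. By (\ref{ms}), and by the maximum principle with the superharmonic barrier $|z|^{-4}$,
\begin{equation}\label{barrier}
\|u-v\|_{L^3}\le C,\qquad |u-v|\le(2/|z|)^4 .
\end{equation}
So the set $S=\{\frac14<u<\frac34\}$ lies in $\{|z|<3\}$ and has volume at most $C$.

Choose a smooth function $\psi$ with $\psi(0)=0$, $\psi(1)=1$ and $0\le\psi'\le3$, such that $\psi'$ is supported in $(\frac14,\frac34)$. The boundary values of $u_i$ are $0$ or $1$, so we may test its equation against $\psi(u_i)-u_i$. In the limit this gives
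\[
\mathcal E=\int\psi'(u)|\nabla u|^2\le3\int_S|\nabla u|^2\le C\|\nabla u\|^2_{L^3(S)} .
\]
Now apply \eqref{kato} with $w=|\nabla u|$ and $a=1$. Use a radial cutoff on $\Sigma(t,\Lambda)$ that equals $1$ for $2t\le|z|\le\Lambda/4$ and vanishes for $|z|\le t$ and $|z|\ge\Lambda/2$. Since $|\nabla u|\le C'/|z|$ near $0$, \eqref{quad} shows that the inner part of the cutoff contributes $O(t^2\log^2t)$. Letting $t\to0$ and using (\ref{ms}), we get $\|\nabla u\|^2_{L^3(S)}\le C\Lambda^{-2}\mathcal E$.

Thus $\mathcal E\le C\Lambda^{-2}\mathcal E$ with $C$ absolute. We fix $\Lambda$ so large that this forces $u$ to be constant. By \eqref{barrier}, every point of $\Sigma_\Lambda$ with $|z|\ge3$ then lies in $\Gamma$. In the original scale, the radius $4R$ is as required. This proves \eqref{bdry}.

Apply the divergence theorem to the field $z$ on $\Sigma(t,R)\cap\BB(0,\rho)$, and discard the inner boundary term, which is negative. This shows that $\rho^{-6}\Vol(\Sigma(t,R)\cap\BB(0,\rho))$ is nondecreasing in $\rho$ and at most $R^{-5}\mathcal H^5(\partial\Sigma_R)$. Letting $t\to0$ and using \eqref{bdry}, we obtain $\Vol(\Sigma\cap\BB(0,\rho))\le C'\rho^6$ for all $\rho$.

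So $\Sigma$ is a finite cover of a properly embedded hypersurface of $\R^7\setminus\{0\}$. That hypersurface is two-sided and stable, and by (\ref{ss}) its closure is smooth. The closure is complete, and it is stable because a point has zero capacity. By (\ref{bern}) it is a hyperplane.
\end{proof}

\end{document}
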